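\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Isom}{Isom}

\begin{document}
\subjclass[2020]{14E08 14M20 14P05 14D06}
\keywords{stable rationality; real threefold; quadric surface bundle; isogeny; Ch\^atelet surface}

\title{Stably rational real quadric surface bundles}
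\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every positive quadratic polynomial $p$, the real threefold $x^2+y^2+z^2=u\,p(u)$ becomes rational over $\R$ after taking its product with $\A^4$. This answers a question of Colliot-Th\'el\`ene and Pirutka, which was open already for $p=u^2+1$. We deduce that a real quadric surface bundle over the projective line with at most four singular geometric fibers, all irreducible, is stably rational if and only if its real locus is non-empty and connected. The main step is the invariance of the stable birational type of these threefolds under an isogeny of degree three of the associated elliptic curve.
\end{abstract}

\maketitle

\section*{Introduction}

By a classical theorem of Comessatti \cite{Co12}, a smooth projective real surface fibered in conics over $\PP^1_{\R}$ is rational over $\R$ as soon as its real locus is non-empty and connected. In every dimension, this topological condition is necessary for a smooth projective real variety $X$ to be \emph{stably rational}, that is, for $X\times\A^n$ to be rational over $\R$ for some $n$. In dimension three, obstructions coming from intermediate Jacobians \cite{BW20,BW23,HT21} show that it does not imply rationality, even for varieties which are rational over $\C$.

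In this article, we consider threefolds fibered in quadric surfaces over $\PP^1_{\R}$. Colliot-Th\'el\`ene and Pirutka \cite{CP24} asked whether such a threefold is stably rational when its real locus is non-empty and connected. They found a counterexample with reducible geometric fibers, and left the question open when all geometric fibers are irreducible. They singled out the family
\[
x^2+y^2+z^2=u\,p(u),\tag{$*$}
\]
where $p\in\R[u]$ is non-constant, separable and positive on $\R$, for which the Brauer group and the intermediate Jacobian give no obstruction. They showed that many members of this family have universally $\mathrm{CH}_0$-trivial smooth projective models, which is a necessary condition for stable rationality. When $\deg p=2$, they proved this if the elliptic curve $z^2=u\,p(u)$ has non-negative $j$-invariant or has complex multiplication of a suitable type. At the end of their introduction, they record that rationality, stable rationality and retract rationality all remain undecided, already for
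\[
x^2+y^2+z^2=u(u^2+1).
\]
Benoist and Pirutka \cite{BP24} then constructed members of $(*)$ over the field of real Puiseux series which are not stably rational, in every degree and in particular with $\deg p=2$. They point out that over $\R$, no member of the family was known to be stably rational.

We settle the question of stable rationality for all quadratic polynomials $p$, see Theorem \ref{thm:main}:

\begin{thm*}
Let $p\in\R[u]$ be a polynomial of degree two which is positive on $\R$. Then the product with $\A^4$ of the threefold $x^2+y^2+z^2=u\,p(u)$ is rational over $\R$.
\end{thm*}

In particular all these threefolds are retract rational. For $p=u^2+1$, the product with $\A^3$ is already rational (Example \ref{exa:CP}). We deduce a stable analogue of Comessatti's theorem (Theorem \ref{thm:classification}): a quadric surface bundle over $\PP^1_{\R}$ with at most four singular geometric fibers, all irreducible, is stably rational exactly when its real locus is non-empty and connected. We do not decide whether the threefolds $(*)$ are rational, and we do not treat the case $\deg p\geq4$.

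The examples of Benoist and Pirutka imply that no finite list of constructions of bounded degree can prove the theorem (Remark \ref{rem:unbounded}). Accordingly, our proof iterates one construction an unbounded number of times. Writing $X_P$ for the threefold $x^2+y^2+z^2=P(u)$, we show that $X_P\times\A^4$ is birational to $X_{\hat P}\times\A^4$, where the curve $z^2=\hat P(v)$ is the image of $z^2=P(u)$ under a certain isogeny of degree three. After finitely many such isogenies, we reach an open range of cubics $P$ for which $X_P$ carries a special pencil of hyperplane sections. The generic member of this pencil is one of the stably rational Ch\^atelet surfaces of Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS85}. The use of pencils of such surfaces to produce stably rational threefolds goes back to their paper. Their theorem was recently extended to further quartic del Pezzo surfaces by Tschinkel and Zhang \cite{TZ26}, but we only need the original case.

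The article is organized as follows. Section 1 collects the two results that we quote, a lemma on Weil restrictions and a normal form for real cubics. Section 2 establishes the invariance under isogenies. In section 3, we construct the pencils and prove the theorem above. Section 4 contains the classification of stably rational quadric surface bundles with at most four singular fibers.

\section{Preliminaries}

Varieties, rational maps and rationality are understood over the base field under consideration, which is $\R$ unless another one is specified. We write $X\sim Y$ if $X$ and $Y$ are birational. For a triple $q=(q_1,q_2,q_3)$ of elements of a commutative ring, we put $|q|^2=q_1^2+q_2^2+q_3^2$. The discriminant of a monic cubic is
\begin{equation}\label{eq:disc}
\disc(u^3+c_2u^2+c_1u+c_0)=c_2^2c_1^2-4c_1^3-4c_2^3c_0-27c_0^2+18c_2c_1c_0.
\end{equation}

\subsection{Ch\^atelet surfaces and quadratic forms}

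\begin{thm}\label{thm:BCSS}$($\cite[Th\'eor\`eme 1]{BCSS85}$)$
Let $K$ be a field of characteristic zero and let $F\in K[u]$ be a monic irreducible cubic whose discriminant $\delta$ is not a square in $K$. Then the product with $\A^3_K$ of the surface $y^2-\delta z^2=F(u)$ is rational over $K$.
\end{thm}

The next result is needed in section 4 only.

\begin{thm}\label{thm:Witt}$($Witt \cite{Wi37}$)$
For non-degenerate quadratic forms over $\R(u)$, the following hold:

a) A form of rank at least three which is indefinite at all but finitely many $u\in\R$ is isotropic.

b) Two forms with the same rank, the same determinant modulo squares and the same signature at all but finitely many $u\in\R$ are isometric.
\end{thm}

\subsection{Weil restrictions of quadric surfaces}

\begin{lem}\label{lem:Weil}
Let $L/K$ be an extension of degree three of fields of characteristic zero and let $Q\subset\PP^3_K$ be a smooth quadric. Then the Weil restriction $\Res_{L/K}(Q_L)$ is birational over $K$ to $Q\times\A^4_K$.
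\end{lem}

\begin{proof}
A geometric point of $\Res_{L/K}(Q_L)$ is a triple of points of $Q$ indexed by the embeddings of $L$ in an algebraic closure of $K$. Sending a general triple to the plane that it spans is Galois equivariant, so it defines a dominant rational map over $K$ to the dual projective space. Let $E$ be the function field of this space and let $C$ be the generic plane section of $Q$, a smooth conic over $E$. The generic fiber of our map is birational to the open subset $U\subset\Res_{LE/E}(C_{LE})$ of triples of distinct points.

Choose a generator $\theta$ of $L$ over $K$. An isomorphism from $\PP^1$ to a conic is freely determined by the images of three distinct points. So $f\mapsto f(\theta)$ is an isomorphism from $\Isom(\PP^1_E,C)$ onto $U$. Consider now the morphism $\Isom(\PP^1_E,C)\rightarrow C$, $f\mapsto f(\infty)$. Over $E(C)$, the conic $C$ marked by its generic point is isomorphic to $(\PP^1,\infty)$. The generic fiber of this morphism is thus isomorphic to the group of affine transformations of the line, and $U\sim C\times\A^2_E$.

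It follows that $\Res_{L/K}(Q_L)\sim Z\times\A^2_K$, where $Z$ is the variety of pairs formed by a point of $Q$ and a plane through it. As $Z$ is a Zariski locally trivial $\PP^2$-bundle over $Q$, the lemma follows.
\end{proof}

\subsection{Real cubics with one real root}

\begin{defn}
A monic cubic $P=u^3+c_2u^2+c_1u+c_0\in\R[u]$ is called \emph{admissible} if $\disc(P)<0$, that is, if it is separable with exactly one real root. We then put
\[
X_P=\{(u,q)\in\A^1\times\A^3,\ |q|^2=P(u)\}\qquad\textrm{and}\qquad J(P)=-\frac{(c_2^2-3c_1)^3}{\disc(P)}.
\]
\end{defn}

The threefold $X_P$ is smooth, geometrically integral and has real points, so its function field is formally real. A translation of the variable $u$ changes neither $J(P)$ nor the isomorphism class of $X_P$. After rescaling $q$, every threefold $(*)$ with $\deg p=2$ is of the form $X_P$.

We will use twice the following special case of \eqref{eq:disc}:
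\begin{equation}\label{eq:disc-special}
\disc\left(u^3+\varepsilon(au+b)^2\right)=\varepsilon^2b^3(4\varepsilon a^3-27b).
\end{equation}

\begin{lem}\label{lem:normal}
Every admissible cubic has a translate of the form
\[
P_{a,b}=u^3-(au+b)^2,\qquad a,b\in\R,\ b\neq0.
\]
The number $\kappa=a^3/b$ satisfies $\kappa>-27/4$, and
\begin{equation}\label{eq:J}
J(P_{a,b})=\frac{\kappa(\kappa+6)^3}{4\kappa+27}.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $P=u^3+c_1u+c_0$. If $c_1=0$ and $c_0<0$, then $P$ already has the required form. Otherwise, consider the polynomials
\[
P-(u-r)^3=3ru^2+(c_1-3r^2)u+c_0+r^3,\qquad r\in\R,
\]
with discriminant $\psi(r)=c_1^2-12c_0r-6c_1r^2-3r^4$. The polynomial $\psi$ has a negative root $r$. Indeed, if $c_1\neq0$ then $\psi(0)>0$, and if $c_1=0$ and $c_0>0$ we can take $r=-\sqrt[3]{4c_0}$. For this $r$, the polynomial $P-(u-r)^3$ is the opposite of a square in $\R[u]$, so $P(u+r)=P_{a,b}$ for some $a,b\in\R$. By \eqref{eq:disc-special} we have $\disc(P_{a,b})=-b^3(4a^3+27b)$. This number is negative, hence $b\neq0$ and $4\kappa+27>0$. Finally, the quantity $c_2^2-3c_1$ attached to $P_{a,b}$ is $a(a^3+6b)$, which gives \eqref{eq:J}.
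\end{proof}

We call such a translate a \emph{normal form} of $P$, and $\kappa$ its \emph{parameter}.

\section{Invariance under isogenies of degree three}

In this section, we fix an admissible cubic $P=P_{a,b}$ with parameter $\kappa$, and we put
\[
\hat P(v)=v^3-a^2v^2+18abv+27b^2-16a^3b.
\]

\begin{thm}\label{thm:isogeny}
The cubic $\hat P$ is admissible, and $X_P\times\A^4\sim X_{\hat P}\times\A^4$.
\end{thm}

After recording the formulas that relate $P$ and $\hat P$, we introduce an incidence variety with two projections. Each of them identifies a component of dimension seven with one of the two products.

\subsection{The isogeny}

Put
\[
\varphi(u)=\frac{u^3-4b(au+b)}{u^2}\qquad\textrm{and}\qquad G_v(u)=u^2(\varphi(u)-v)=u^3-vu^2-4abu-4b^2.
\]

\begin{lem}\label{lem:formulas}
With this notation, the following hold:

a) For an indeterminate $s$, we have $G_{\varphi(s)}(u)=(u-s)g(u)$, where $g\in\R(s)[u]$ is a monic quadratic polynomial with discriminant $-16b^2P(s)/s^4$.

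b) We have $\hat P(\varphi(s))=\varphi'(s)^2P(s)$.

c) The cubic $\hat P$ is admissible and
\begin{equation}\label{eq:Jhat}
J(\hat P)=\frac{\kappa(\kappa-54)^3}{(4\kappa+27)^3}.
\end{equation}
\end{lem}

\begin{proof}
Euclidean division gives
\[
g(u)=u^2+\frac{4b(as+b)}{s^2}\,u+\frac{4b^2}{s},
\]
whose discriminant is $16b^2((as+b)^2-s^3)/s^4$. This proves a).

By \eqref{eq:disc}, we have $\disc(G_v)=-16b^2\hat P(v)$. On the other hand $\disc(G_{\varphi(s)})=g(s)^2\disc(g)$, and $g(s)=s^2\varphi'(s)$. Comparing the two expressions yields b).

Finally, we have
\[
\hat P\left(v+\tfrac43a^2\right)=v^3+3\left(av+\tfrac19(4a^3+27b)\right)^2.
\]
So \eqref{eq:disc-special} gives $\disc(\hat P)=-b(4a^3+27b)^3=-b^4(4\kappa+27)^3<0$. The quantity $c_2^2-3c_1$ attached to $\hat P$ is $a(a^3-54b)$, and c) follows.
\end{proof}

\begin{rem}
By b), the map $(u,z)\mapsto(\varphi(u),\varphi'(u)z)$ sends the curve $z^2=P(u)$ to the curve $z^2=\hat P(v)$. It is the isogeny with kernel generated by the non-real inflection point $(0,ib)$, in the form given by V\'elu \cite{Ve71}.
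\end{rem}

\subsection{An incidence variety}

We identify $\A^9$ with the space of polynomial maps $\gamma(u)=\gamma_0+\gamma_1u+\gamma_2u^2$, where $\gamma_0,\gamma_1,\gamma_2\in\A^3$. Let $I\subset\A^1\times\A^1\times\A^9$ be the locally closed subset of triples $(s,v,\gamma)$ such that $|\gamma_2|^2\neq0$ and
\begin{equation}\label{eq:incidence}
|\gamma(u)|^2-P(u)=|\gamma_2|^2\,(u-s)\,G_v(u)
\end{equation}
as polynomials in $u$. The graph of $\gamma$ meets $X_P$ in four points, and \eqref{eq:incidence} requires three of them to lie over a fiber of $\varphi$. This is a variant of the classical construction which attaches to three points of an intersection of two quadrics the fourth point in which their plane meets it.

\begin{lem}\label{lem:first}
Every irreducible locally closed subvariety $I_0\subset I$ of dimension seven is birational to $X_{\hat P}\times\A^4$.
\end{lem}

\begin{proof}
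We use the projection $(s,v,\gamma)\mapsto v$. In \eqref{eq:incidence}, the value of $s$ is recovered from $(v,\gamma)$ by Euclidean division. So the fiber of $I$ over $v$ is the open subset $|\gamma_2|^2\neq0$ of
\[
Y_v=\{\gamma\in\A^9,\ |\gamma|^2\equiv P \bmod G_v\}.
\]

Let us first check that $\dim Y_v\leq6$ for every $v\in\C$. A map $\gamma$ of degree at most two is the same thing as a triple of residue classes modulo the cubic $G_v$. By the Chinese Remainder Theorem, $Y_v$ is the product, over the roots $r$ of $G_v$, of the sets of solutions of $|\gamma|^2\equiv P$ modulo $(u-r)^k$, where $k$ is the multiplicity of $r$. If $k=1$, this set is a quadric in $\A^3$. If $k\geq2$, then every solution has $\gamma(r)\neq0$, because $P$ has no multiple root. The point $\gamma(r)$ lies on a quadric, and each of the next $k-1$ Taylor coefficients of $\gamma$ is subject to one affine equation with non-zero linear part. In both cases the dimension is $2k$, and the multiplicities add up to three.

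It follows that $I_0$ dominates the $v$-line. Let $K=\R(v)$. Since $b\neq0$, the function $\varphi$ has degree three and $L=K[u]/(G_v)$ is a cubic field extension of $K$. Let $\theta\in L$ be the class of $u$, so that $\varphi(\theta)=v$. Over $K$, the map $\gamma\mapsto\gamma(\theta)$ identifies $Y_v$ with the Weil restriction from $L$ to $K$ of the affine quadric $|q|^2=P(\theta)$. By Lemma \ref{lem:formulas} b), the map $q\mapsto\varphi'(\theta)q$ identifies this quadric with $Q_L$, where $Q$ is the affine quadric $|q|^2=\hat P(v)$ over $K$.

Thus $Y_v$ is geometrically integral of dimension six over $K$, and the generic fiber of $I_0$ is dense in it. The projective closure of $Q$ is smooth, so $Y_v\sim Q\times\A^4_K$ by Lemma \ref{lem:Weil}. Since $Q$ is the generic fiber of $X_{\hat P}$ over the $v$-line, we get $I_0\sim X_{\hat P}\times\A^4$.
\end{proof}

Together with Lemma \ref{lem:formulas} c) and Lemma \ref{lem:first}, the next lemma proves Theorem \ref{thm:isogeny}.

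\begin{lem}\label{lem:second}
The set $I$ contains an irreducible locally closed subvariety birational to $X_P\times\A^4$.
\end{lem}

\begin{proof}
We use the morphism $I\rightarrow X_P$, $(s,v,\gamma)\mapsto(s,\gamma(s))$. Let $E$ be the function field of $X_P$ and let $(s,e)\in E\times E^3$ be the generic point, so that $|e|^2=P(s)$. It suffices to show that the generic fiber $I_E$ of this morphism contains a non-empty open subset of $\A^4_E$.

Step 1) \emph{Coordinates.} Let $W\subset E^3$ be the plane orthogonal to $e$. As $|e|^2\neq0$, we have $E^3=Ee\oplus W$. The maps $\gamma$ such that $\gamma(s)=e$ can therefore be written uniquely as
\[
\gamma(u)=\left(1+(u-s)\lambda(u)\right)e+(u-s)\nu(u),
\]
where $\lambda=\lambda_0+\lambda_1u$ has scalar coefficients and $\nu=\nu_0+\nu_1u$ has coefficients in $W$. The polynomial $H=(|\gamma|^2-P)/(u-s)$ has degree at most three in $u$, and its coefficient of $u^3$ is
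\begin{equation}\label{eq:leading}
|\gamma_2|^2=\lambda_1^2|e|^2+|\nu_1|^2.
\end{equation}
By orthogonality,
\begin{equation}\label{eq:H}
H(u)=H_\lambda(u)+(u-s)|\nu(u)|^2,\quad\textrm{where}\quad H_\lambda(u)=\frac{P(s)\left(1+(u-s)\lambda(u)\right)^2-P(u)}{u-s}
\end{equation}
is a polynomial in $u,\lambda_0,\lambda_1$ which does not involve $\nu$.

Step 2) \emph{The equation of $I_E$.} By Lemma \ref{lem:formulas} a), we have $G_v=(u-s)g+(\varphi(s)-v)u^2$. So when $|\gamma_2|^2$ is invertible, \eqref{eq:incidence} holds for some $v$, which is then unique, if and only if $H$ is a linear combination of $(u-s)g$ and $u^2$. Evaluating at $u=s$ shows that the coefficient of the second term must be $H(s)/s^2$. As $g(s)\neq0$, the condition is that $g$ divides $H-H(s)u^2/s^2$.

The field $E$ is formally real and $P(s)=|e|^2$, so $-P(s)$ is not a square in $E$. By Lemma \ref{lem:formulas} a) again,
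\[
E'=E[u]/(g)\simeq E\left(\sqrt{-P(s)}\right)
\]
is a quadratic field extension of $E$. Let $\sigma\in E'$ be the class of $u$. In view of \eqref{eq:H}, the fiber $I_E$ is defined by the condition $|\gamma_2|^2\neq0$ and by the following equation with values in $E'$, which stands for two equations over $E$:
\begin{equation}\label{eq:fiber}
(\sigma-s)\,|\nu(\sigma)|^2=H_\lambda(s)\frac{\sigma^2}{s^2}-H_\lambda(\sigma).
\end{equation}

Step 3) \emph{Solving the equation.} The map $\nu\mapsto\nu(\sigma)$ is an $E$-linear isomorphism from $W\oplus Wu$ onto $W\otimes_EE'$. Since $E^3=Ee\oplus W$ is an orthogonal sum, the restriction of $|\cdot|^2$ to $W$ has determinant $P(s)$ modulo squares. It therefore becomes hyperbolic over the very same field $E'$. Choose $E'$-linear coordinates $\xi,\eta$ on $W\otimes_EE'$ in which $|\nu(\sigma)|^2=\xi\eta$. Where $\xi$ is invertible, \eqref{eq:fiber} expresses $\eta$ as a regular function of $\lambda$ and $\xi$, and imposes nothing else. This part of the solution set of \eqref{eq:fiber} is thus isomorphic to $\A^2_E\times\Res_{E'/E}(\mathbb{G}_m)$, an open subset of $\A^4_E$.

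Finally, since $E$ is formally real, \eqref{eq:leading} shows that $|\gamma_2|^2$ is non-zero at every $E$-point of this set with $\lambda_1\neq0$. So the condition $|\gamma_2|^2\neq0$ leaves a non-empty open subset of $\A^4_E$.
\end{proof}

\section{Families of stably rational threefolds}

This section is devoted to the proof of our main result.

\begin{thm}\label{thm:main}
For every admissible cubic $P$, the variety $X_P\times\A^4$ is rational over $\R$.
\end{thm}

There are two steps. Proposition \ref{prop:negative} treats the cubics having a normal form with negative parameter. Lemma \ref{lem:termination} then shows that every admissible cubic is brought to this range by finitely many applications of Theorem \ref{thm:isogeny}. The following special case illustrates the first step.

\begin{example}
For $P=u^3\pm1$, write the equation of $X_P$ as $x^2+y^2=u^3\pm1-z^2$. Over $\R(z)$, the right hand side is an irreducible cubic in $u$ with discriminant $-27(z^2\mp1)^2$, which is $-1$ modulo squares. Theorem \ref{thm:BCSS} applies to the generic member of the pencil of hyperplane sections $z=\mathrm{const}$, so $X_P\times\A^3$ is rational.
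\end{example}

\subsection{A pencil of Ch\^atelet surfaces}

For other cubics, the pencil has to be chosen with more care. It is provided by the next identity.

\begin{lem}\label{lem:identity}
Let $b\in\R$ and $h=4+27b$, and let $D(\alpha,\beta)$ be the discriminant of the cubic $P_{1,b}(u)-(\alpha u+\beta)^2$. Then $h^2D=f_2^3-f_3^2$, where
\begin{align*}
f_2&=9\beta^2+8\alpha\beta-12b\alpha^2-bh,\\
f_3&=27\beta^3+36\alpha\beta^2+(8-54b)\alpha^2(\beta-b\alpha)+h\left((2+9b)\beta-2b\alpha\right).
\end{align*}
\end{lem}

\begin{proof}
The cubic is $u^3-(\alpha^2+1)u^2-2(\alpha\beta+b)u-(\beta^2+b^2)$. Using \eqref{eq:disc} and the relation $(\alpha^2+1)(\beta^2+b^2)=(\alpha\beta+b)^2+(\beta-b\alpha)^2$, we find
\[
-D=4(\alpha^2+1)^2(\beta-b\alpha)^2+4(\alpha\beta+b)^3+36(\alpha\beta+b)(\beta-b\alpha)^2+27(\beta^2+b^2)^2.
\]
Both $f_2^3-h^2D$ and $f_3^2$ are even polynomials in $(\alpha,\beta)$ of degree six without constant term. On expanding them, one obtains in both cases the following homogeneous components of degrees two, four and six:
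\begin{align*}
&h^2\left((2+9b)\beta-2b\alpha\right)^2,\\[4pt]
&h\big((108+486b)\beta^4+(144+540b)\alpha\beta^3+(32-216b-972b^2)\alpha^2\beta^2\\
&\qquad+(-64b+288b^2+972b^3)\alpha^3\beta+(32b^2-216b^3)\alpha^4\big),\\[4pt]
&729\beta^6+1944\alpha\beta^5+(1728-2916b)\alpha^2\beta^4+(576-4320b+2916b^2)\alpha^3\beta^3\\
&\qquad+(64-1440b+6804b^2)\alpha^4\beta^2-2b(8-54b)^2\alpha^5\beta+b^2(8-54b)^2\alpha^6.\qedhere
\end{align*}
\end{proof}

\begin{rem}
When $P_{1,b}$ is separable, the sextic $D=0$ is the dual curve of the smooth cubic $z^2=P_{1,b}(u)$, and the conic $f_2=0$ passes through six of its nine cusps. Equations of the shape $f_2^3-f_3^2$ for sextics with six cusps on a conic are classical \cite{Za29}. What matters here is that $f_3$ is an odd polynomial and that, for $h<0$, the conic is a real ellipse.
\end{rem}

\begin{prop}\label{prop:negative}
If $P=P_{a,b}$ is admissible with parameter $\kappa<0$, then $X_P\times\A^3$ is rational over $\R$.
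\end{prop}

\begin{proof}
We have $a\neq0$, and the substitution $(u,q)\mapsto(a^2u,a^3q)$ reduces us to the case $a=1$, $b=1/\kappa$. As $-27/4<\kappa<0$, both $b$ and $h=4+27b$ are then negative. The quadratic form $9\beta^2+8\alpha\beta-12b\alpha^2$ has discriminant $16h<0$, and $bh>0$. So
\[
\alpha u+\beta\longmapsto\frac{9\beta^2+8\alpha\beta-12b\alpha^2}{bh}
\]
is a positive definite quadratic form on the space of real polynomials of degree at most one. Let $\ell_1,\ell_2$ be an orthonormal basis of this space.

Step 1) \emph{The pencil.} Consider the hyperplanes $q_1+tq_2=\ell_t(u)$, where $\ell_t=\ell_1+t\ell_2$. The formulas
\[
q_1=\frac{\ell_t(u)}{1+t^2}-tw,\qquad q_2=\frac{t\,\ell_t(u)}{1+t^2}+w
\]
define a birational change of coordinates from $(u,t,w,q_3)$ to $(u,q_1,q_2,q_3)$. Its inverse is given by $t=-(q_1-\ell_1(u))/(q_2-\ell_2(u))$ and $w=(q_2-tq_1)/(1+t^2)$. In the new coordinates, the equation of $X_P$ reads
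\begin{equation}\label{eq:Chatelet}
q_3^2+(1+t^2)w^2=F(u),\qquad\textrm{where}\quad F(u)=P(u)-\frac{\ell_t(u)^2}{1+t^2}
\end{equation}
is a monic cubic over $\R(t)$. Putting $\rho=\sqrt{1+t^2}$ and $m=\ell_t/\rho$, we have $F=P-m^2$.

Step 2) \emph{The cubic $F$ is irreducible over $\R(t)$.} Otherwise it has a root $r\in\R(t)$. Then $(r,m(r))$ is a rational map from the conic $\rho^2=1+t^2$ to the curve $z^2=P(u)$, which has genus one. This map is constant, so $r\in\R$ and
\[
(\ell_1(r)+t\ell_2(r))^2=P(r)(1+t^2).
\]
Since $1+t^2$ has simple roots, both sides vanish. Hence $\ell_1(r)=\ell_2(r)=0$, which is absurd because the constant $1$ is a linear combination of $\ell_1$ and $\ell_2$.

Step 3) \emph{The discriminant of $F$.} We evaluate the polynomials of Lemma \ref{lem:identity} at the coefficients of $m$. As $\ell_1,\ell_2$ is orthonormal, we have $f_2(m)=0$. As $f_3$ is odd, we have $f_3(m)=\rho\,\tau$ for some $\tau\in\R(t)$. Therefore
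\[
\delta=\disc(F)=-(1+t^2)\,(\tau/h)^2.
\]
Since $F$ is irreducible, $\tau\neq0$, and $\delta$ is not a square in $\R(t)$. Equation \eqref{eq:Chatelet} becomes $q_3^2-\delta\,(hw/\tau)^2=F(u)$. By Theorem \ref{thm:BCSS}, the function field of $X_P\times\A^3$ is purely transcendental over $\R(t)$, hence over $\R$.
\end{proof}

\begin{example}\label{exa:CP}
For $P=u(u^2+1)$ we have $J(P)=-27/4$. By \eqref{eq:J}, a normal form of $P$ cannot have a non-negative parameter. So the product with $\A^3$ of the threefold $x^2+y^2+z^2=u(u^2+1)$ is rational over $\R$.
\end{example}

\subsection{Iterating the isogeny}

Let $P_0$ be a normal form of an admissible cubic $P$. By Lemmas \ref{lem:normal} and \ref{lem:formulas} c), we can choose inductively a normal form $P_{n+1}$ of $\hat P_n$. Let $\kappa_n$ be the parameter of $P_n$.

\begin{lem}\label{lem:termination}
There exists $n\geq0$ such that $\kappa_n<0$.
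\end{lem}

\begin{proof}
Suppose that $\kappa_n\geq0$ for all $n$. If $\kappa_n=0$ for some $n$, then $\hat P_n=v^3+27b^2$ for some $b\neq0$. So $J(P_{n+1})=0$, and \eqref{eq:J} gives $\kappa_{n+1}=0$, that is, $P_{n+1}=u^3-b'^2$ for some $b'\in\R$. This cubic is not a translate of $u^3+27b^2$, a contradiction.

So $\kappa_n>0$, and hence $J(P_n)>0$, for all $n$. Since $J(P_{n+1})=J(\hat P_n)$, formula \eqref{eq:Jhat} then forces $\kappa_n>54$ for all $n$, and \eqref{eq:J} gives $J(P_n)>1$ for all $n$. But the same two formulas show that
\[
\frac{J(P_{n+1})}{J(P_n)}=\left(\frac{\kappa_n-54}{\kappa_n+6}\right)^3\frac{1}{(4\kappa_n+27)^2}<\frac12,
\]
so that $J(P_n)$ tends to zero. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $n$ as in Lemma \ref{lem:termination}. By Theorem \ref{thm:isogeny},
\[
X_P\times\A^4\simeq X_{P_0}\times\A^4\sim X_{P_1}\times\A^4\sim\cdots\sim X_{P_n}\times\A^4,
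\]
and the last variety is rational by Proposition \ref{prop:negative}.
\end{proof}

\begin{rem}\label{rem:unbounded}
Lemma \ref{lem:termination} uses the archimedean property of $\R$, and this cannot be avoided. Indeed, by \cite[Theorem 1.1]{BP24}, the threefold
\[
x^2+y^2+z^2=(u-1)(u^2+t)
\]
is not stably rational over the real closed field $\bigcup_{n\geq1}\R((t^{1/n}))$, whereas by Theorem \ref{thm:main} it is stably rational over $\R$ for every real value $t>0$.

As in \cite[\S 1.2]{BP24}, it follows that the degrees of the parametrizations tend to infinity as $t$ tends to zero. The existence of mutually inverse rational maps of degree at most $N$ between $\A^7$ and the product of this threefold with $\A^4$ is a semi-algebraic condition on $t$. If it held for arbitrarily small $t>0$, it would hold on an interval $(0,\varepsilon)$, hence over the field of Puiseux series by the Tarski--Seidenberg principle.
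\end{rem}

\section{Classification up to four singular fibers}

In this section, a \emph{quadric surface bundle} $\pi:X\rightarrow\PP^1_{\R}$ is a smooth threefold defined in the projectivization of a vector bundle of rank four on $\PP^1_{\R}$ by a quadratic form with values in a line bundle. We assume that all geometric fibers of $\pi$ are integral surfaces, that is, that the form has rank at least three at every point.

Near a singular fiber, the form can be diagonalized with three invertible entries, and the smoothness of $X$ at the vertex means that the fourth entry has a simple zero. So the determinant vanishes exactly at the singular fibers, and does so to order one. It is a section of the square of a line bundle, hence the number of singular geometric fibers is even.

\begin{thm}\label{thm:classification}
Let $\pi:X\rightarrow\PP^1_{\R}$ be a quadric surface bundle as above, with at most four singular geometric fibers. Then the following are equivalent:

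a) $X(\R)$ is non-empty and connected.

b) $X\times\A^4$ is rational over $\R$.

c) $X$ is stably rational over $\R$.
\end{thm}

\begin{proof}
Clearly b) implies c). The number of connected components of the real locus is a stable birational invariant of smooth projective real varieties (see e.g. \cite[\S 1.1]{CP24}), so c) implies a). Let us assume a), and let $\Phi$ be a quadratic form over the function field of $\PP^1_{\R}$ which defines the generic fiber of $\pi$.

If every real fiber has a real point, then $\Phi$ is isotropic by Theorem \ref{thm:Witt} a), and $X$ is rational. Otherwise, choose the coordinate $u$ so that the fiber over $\infty$ is smooth and has no real point. As $X(\R)$ is compact, connected and Zariski dense in $X$, its image is an interval $[r_1,r_2]$ with $r_1<r_2$.

Let $n(u)\in\{0,2,4\}$ be the absolute value of the signature of a smooth real fiber. This function is locally constant, it equals $4$ exactly outside $[r_1,r_2]$, and it changes by $2$ across each real singular fiber. In particular the fibers over $r_1$ and $r_2$ are singular. Every real singular fiber has a real vertex, so it lies over $[r_1,r_2]$. Let $d\in\R[u]$ be the monic separable polynomial whose roots correspond to the singular geometric fibers. It has degree two or four. Since $\Phi$ is definite for large $u$, its determinant is $d$ modulo squares.

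By Theorem \ref{thm:Witt} b), the data of $d$ and $n$ determine $\Phi$ up to similarity. Indeed, multiplication by a suitable polynomial changes the signs of the signatures on finitely many intervals in any prescribed way, and it preserves the determinant of a form of rank four modulo squares. There are three cases.

1) The polynomial $d$ has degree two. The successive values of $n$ are $4,2,4$, so $\Phi$ is similar to $\langle1,1,1,d\rangle$. Then $X$ is birational to the sphere $|q|^2+(u-r_1)(u-r_2)=0$, which is rational.

2) The polynomial $d$ has four real roots $r_1,\ldots,r_4$. The successive values of $n$ are $4,2,0,2,4$, so $\Phi$ is similar to $\langle u-r_1,\ldots,u-r_4\rangle$. The equation $\sum_{i=1}^4(u-r_i)x_i^2=0$ can be solved for $u$, so $X$ is birational to $\PP^3_{\R}$.

3) The polynomial $d$ has degree four and exactly two real roots. As in case 1), $X$ is birational to the threefold $|q|^2=-d(u)$. The substitution $u=r_2-1/u'$, $q=q'/u'^2$ turns this equation into
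\[
|q'|^2=-u'^4\,d(r_2-1/u').
\]
The right hand side is a separable cubic in $u'$ with exactly one real root. Its leading coefficient is the derivative of $d$ at $r_2$, which is positive. So $X$ is birational to $X_P$ for an admissible cubic $P$, and b) follows from Theorem \ref{thm:main}.
\end{proof}

The incidence variety of section 2 relies on the bound $\deg P\leq4$, which leaves a single residual point of intersection. It has no evident analogue for more singular fibers, and the following part of the question of Colliot-Th\'el\`ene and Pirutka is not reached by our method.

\begin{question}
Is the threefold $(*)$ stably rational over $\R$ for every positive separable polynomial $p$ of degree at least four?
\end{question}

\end{document}
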